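\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\rest}{\upharpoonright}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CU}{\mathcal U}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\dl}{\mathfrak d_\lambda}
\newcommand{\code}[1]{\ulcorner #1\urcorner}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Maximal clones on regular and singular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

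\begin{abstract}
Gavrilov asked whether every proper clone lies in a maximal clone. We prove in
ZFC that the answer is negative on every infinite regular cardinal, including
$\omega$, and positive on every singular strong limit cardinal. On
$\aleph_\omega$ it is independent of ZFC.
\end{abstract}

\maketitle

\section{Introduction}

On a finite set, a collection of operations generates all operations exactly
when it is contained in no maximal clone. In 1959 Gavrilov \cite{Gav} asked
whether this completeness criterion survives on a countable set, that is,
whether every proper clone on $\omega$ lies in a maximal one. The best earlier
results known to us are due to Goldstern and Shelah. They found a
counterexample on $\omega$ under the Continuum Hypothesis \cite{GS1}, and later
one on each regular uncountable $\lambda$ with $2^\lambda=\lambda^+$
\cite{GS2}. This left open whether any such hypothesis is needed, and what
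happens at singular cardinals; see the survey \cite{GP} for background. We show
that ZFC alone gives a counterexample on every infinite regular cardinal, and
that there is no counterexample on a singular strong limit cardinal. For
$\aleph_\omega$ the question is independent of ZFC.

The counterexamples echo an idea from Laflamme's work on ordinal
ultrafilters \cite{Laf}. To obtain an ultrafilter none of whose quotients is
simpler than itself, he builds it together with a transfinite sequence of
equivalence relations, any finitely many of which remain nested and widely
branching on every member of the ultrafilter. We use a similar sequence to make
sure that a certain chain of proper clones has no last member.

Throughout, $\lambda$ is an infinite cardinal. An \emph{operation} on $\lambda$
is a function $f:\lambda^n\to\lambda$ with $1\leq n<\omega$, and $\CO_\lambda$
is the set of all operations. We write $\bar x$ for a finite tuple, $f\leq g$
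for the pointwise order, and $g^k$ for the $k$-th iterate of a unary operation.

\begin{defn}
A \emph{clone} on $\lambda$ is a subset of $\CO_\lambda$ which contains the
projections and is closed under composition.
\begin{enumerate}
\item A clone is \emph{proper} if it differs from $\CO_\lambda$, and
\emph{maximal} if it is maximal among the proper clones.
\item A clone is \emph{exceptional} if it is proper and lies in no maximal
clone.
\item The lattice $\Cl(\lambda)$ of all clones on $\lambda$ is \emph{dually
atomic} if it has no exceptional member.
\end{enumerate}
\end{defn}

The clone generated by $\CF\sub\CO_\lambda$ is denoted by $\la\CF\ra$.
Operations act on sequences coordinatewise: for $r_1,\dots,r_n\in{}^I\lambda$,
the sequence $f(r_1,\dots,r_n)$ sends $i$ to $f(r_1(i),\dots,r_n(i))$. The
operations under which a set $R\sub{}^I\lambda$ is closed form a clone,
$\Pol(R)$.

Two cardinal invariants will be used. The number $\mathfrak b$ is the least size
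of a subset of ${}^\omega\omega$ which no single function eventually dominates.
For regular $\lambda$, the number $\dl$ is the least size of a cofinal subset
of $({}^\lambda\lambda,\leq)$; by diagonalization, $\dl>\lambda$. An ultrafilter
on a regular $\lambda$ is \emph{uniform} if it contains no bounded set.

\section{Basic clone constructions}

We begin with some well-known facts.

\begin{prop}\label{folk}
\begin{enumerate}
\item If $D$ is a proper clone and $\la D\cup\CF\ra=\CO_\lambda$ for some finite
$\CF$, then $D$ lies in a maximal clone.
\item If $p:\lambda^2\to\lambda$ is injective, then every operation has the form
$u\circ q$ with $u$ unary and $q\in\la\{p\}\ra$.
\item If $\emptyset\neq Y\subsetneq\lambda$, then the clone of all operations
under which $Y$ is closed lies in a maximal clone.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A clone containing $D$ is proper exactly when it does not contain $\CF$. As
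$\CF$ is finite, this property passes to unions of chains, and Zorn's Lemma
applies.

(2) By iterating $p$ we get injective operations of every arity.

(3) Fix $b\notin Y$. The clone in question omits the constant $b$. Given any
operation $f$, let $f'(\bar x,z)$ be $f(\bar x)$ if $z=b$, and $z$ otherwise.
Then $Y$ is closed under $f'$, and $f(\bar x)=f'(\bar x,b)$. So (1) applies,
with $\CF$ consisting of the constant $b$.
\end{proof}

In (1) the finite set can be replaced by one of size $\lambda$.

\begin{lem}\label{absorb}
If $C$ is an exceptional clone on $\lambda$ and $|\CF|\leq\lambda$, then
$\la C\cup\CF\ra$ is exceptional.
\end{lem}

\begin{proof}
It suffices to see that $\la C\cup\CF\ra$ is proper. For finite $\CF$ this is
Proposition \ref{folk}(1). We may therefore assume that $C$ contains the
constant $0$ and an injective binary operation. The set of all $a$ such that
the constant $a$ belongs to $C$ is nonempty and closed under $C$. By
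Proposition \ref{folk}(3), it is all of $\lambda$.

By Proposition \ref{folk}(2) there are unary operations $u_\alpha$, for
$\alpha<\lambda$, which together with $C$ generate every member of $\CF$. Put
$u(\alpha,x)=u_\alpha(x)$. Then $\CF$ is contained in the proper clone
$\la C\cup\{u\}\ra$.
\end{proof}

Next we attach a clone to an ultrafilter. The use of such clones, and of the
resulting comparison of growth rates, is due to Goldstern and Shelah
\cite{GS1}, who worked on $\omega$.

\begin{defn}
Let $\lambda$ be regular and $\CU$ a uniform ultrafilter on $\lambda$.
\begin{enumerate}
\item For unbounded $A\sub\lambda$, let $h_A(\alpha)=\min\{a\in A:a>\alpha\}$.
\item $C_\CU$ is the clone generated by all operations $f$ for which there is an
$A\in\CU$ with $f(\bar x)\leq h_A(\max\bar x)$ for all $\bar x$.
\item For an $n$-ary operation $f$ and $\alpha<\lambda$, let
\[ f^*(\alpha)=\sup\{f(\bar x)+1:\bar x\in\alpha^n\}. \]
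\end{enumerate}
\end{defn}

\noindent By regularity, $f^*$ is a nondecreasing function from $\lambda$ to
$\lambda$. Note that $C_\CU$ contains every operation bounded by $\max$. It also
contains every constant $\beta$, as witnessed by $A=\lambda\sm\beta$.

\begin{prop}\label{chain}
Let $\lambda$ be regular and $\CU$ a uniform ultrafilter on $\lambda$ such that
\[ (\forall g\in{}^\lambda\lambda)(\exists w\in{}^\lambda\lambda)
(\forall A\in\CU)(\forall k<\omega)(\exists\alpha<\lambda)\quad
(h_A\circ g)^k(\alpha)<w(\alpha). \tag{$*$} \]
Then $C_\CU$ is exceptional, and the clones containing it form a chain.
\end{prop}

Two lemmas give the result. The first holds for any uniform ultrafilter.

\begin{lem}\label{compare}
\begin{enumerate}
\item If $D\supseteq C_\CU$ is a clone, $f\in D$ and $g\leq f$, then $g\in D$.
\item For any operations $f$ and $g$, either $g\in\la C_\CU\cup\{f\}\ra$ or
$f\in\la C_\CU\cup\{g\}\ra$.
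\end{enumerate}
\end{lem}

\begin{proof}
(1) The operation $m(\bar x,z)=\min\{g(\bar x),z\}$ is in $C_\CU$, and
$g(\bar x)=m(\bar x,f(\bar x))$.

(2) By symmetry, suppose that $A=\{\alpha:g^*(\alpha)\leq f^*(\alpha)\}$ is in
$\CU$. Let $n$ be the arity of $f$. Given $\bar x$, put
$\alpha=h_A(\max\bar x)$. Then $g(\bar x)<g^*(\alpha)\leq f^*(\alpha)$, so we
can choose $u_1(\bar x),\dots,u_n(\bar x)<\alpha$ with
\[ g(\bar x)\leq f(u_1(\bar x),\dots,u_n(\bar x)). \]
Each $u_i$ is in $C_\CU$, as witnessed by $A$. Now apply (1).
\end{proof}

\begin{lem}\label{notop}
If $\CU$ satisfies $(*)$, then $\la C_\CU\cup\{f\}\ra$ is proper for every
operation $f$.
\end{lem}

\begin{proof}
Put $g(\alpha)=\max\{\alpha,f^*(\alpha+1)\}$. Let $D$ consist of the operations
$p$ for which there are $A\in\CU$ and $k<\omega$ with
\[ p(\bar x)\leq(h_A\circ g)^k(\max\bar x)\quad\text{for all }\bar x. \]
Each $h_A\circ g$ is nondecreasing and above the identity, and it can only grow
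when $A$ shrinks. Since $\CU$ is closed under finite intersections, $D$ is a
clone. It contains $f$ and the generators of $C_\CU$, and it omits the function
$w$ which $(*)$ provides for $g$.
\end{proof}

Proposition \ref{chain} now follows. If $D$ and $D'$ were incomparable clones
containing $C_\CU$, then any $f\in D\sm D'$ and $g\in D'\sm D$ would contradict
Lemma \ref{compare}(2). So these clones form a chain, and $C_\CU$ is proper by
Lemma \ref{notop}. If $D\supseteq C_\CU$ is proper and $f\notin D$, then $D$ is
strictly contained in $\la C_\CU\cup\{f\}\ra$, which is again proper. Thus $D$
is not maximal.

\section{Regular and singular cardinals}

Here are the main results. The first removes the hypothesis
$2^\lambda=\lambda^+$ from the theorems of \cite{GS1} and \cite{GS2} that
$\Cl(\lambda)$ is not dually atomic. Its case $\lambda=\omega$ answers
Gavrilov's question in ZFC.

\begin{theorem}\label{regular}
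If $\lambda$ is regular, then $\Cl(\lambda)$ is not dually atomic. In fact there
is an exceptional clone on $\lambda$ whose extensions form a chain.
\end{theorem}

\begin{theorem}\label{singular}
If $\lambda$ is a singular strong limit cardinal, then $\Cl(\lambda)$ is dually
atomic.
\end{theorem}

\begin{theorem}\label{forcing}
For every infinite cardinal $\lambda$ there is a ccc forcing extension in which
$\Cl(\lambda)$ is not dually atomic.
\end{theorem}

Under GCH every singular cardinal is a strong limit, and ccc forcing preserves
cardinals. Hence:

\begin{cor}
\begin{enumerate}
\item Under GCH, $\Cl(\lambda)$ is dually atomic if and only if the infinite
cardinal $\lambda$ is singular.
\item If ZFC is consistent, it does not decide whether $\Cl(\aleph_\omega)$ is
dually atomic.
\end{enumerate}
\end{cor}

For Theorem \ref{regular} we need an ultrafilter satisfying $(*)$. Our construction resembles the
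``eventually infinitely finer'' sequences of equivalence relations of
\cite{Laf}. Our classes are bounded intervals, and infinite branching becomes
arbitrarily large finite branching. Moreover, the nesting is required only at
unboundedly many places, and this is what makes forcing unnecessary. Laflamme
and Zhu \cite{LZ} proved in ZFC that some ultrafilter on $\omega$ has no Q-point
as a finite-to-one image. For $\lambda=\omega$, the existence of an ultrafilter
with $(*)$ is essentially a reformulation of their theorem. We give a direct
construction for all regular $\lambda$.

\begin{defn}
Let $\lambda$ be regular.
\begin{enumerate}
\item An \emph{interval partition} is an equivalence relation on $\lambda$ whose
classes are bounded intervals. It \emph{bounds} a function
$g\in{}^\lambda\lambda$ if each interval $[\alpha,g(\alpha)]$ meets at most two
classes.
\item Let $s$ be a finite set of ordinals, let $E_\xi$ and $F_\xi$ be interval
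partitions for $\xi\in s$, and let $1\leq k<\omega$. We define
\emph{$(s,k)$-trees} by recursion. An $(\emptyset,k)$-tree is a one-element
subset of $\lambda$. If $\xi=\max s$, an $(s,k)$-tree is a subset of a single
$F_\xi$-class which is the union of $k$ many $(s\sm\{\xi\},k)$-trees, no two of
which meet the same $E_\xi$-class.
\end{enumerate}
\end{defn}

\noindent Every $g$ is bounded by some interval partition. Indeed, take a
continuous increasing sequence $\la e_i:i<\lambda\ra$ in $\lambda$ with $e_0=0$
and $e_{i+1}>g(\alpha)$ for all $\alpha<e_i$, and use the classes
$[e_i,e_{i+1})$.

We also need the following observation. If $\CF\sub{}^\lambda\lambda$ and
$|\CF|<\dl$, then some $w\in{}^\lambda\lambda$ exceeds each member of $\CF$ at
unboundedly many points. Otherwise, by regularity, the functions
$\max\{f,\gamma\}$ with $f\in\CF$ and $\gamma<\lambda$ would form a cofinal
family of size less than $\dl$.

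\bigskip

\noindent{\bf Proof of Theorem \ref{regular}.} Trees satisfy a pigeonhole
principle.

\begin{lem}\label{pigeon}
\begin{enumerate}
\item If $s'\sub s$ and $1\leq k'\leq k$, then every $(s,k)$-tree contains an
$(s',k')$-tree.
\item If an $(s,2k)$-tree is covered by two sets, then one of them contains an
$(s,k)$-tree.
\end{enumerate}
\end{lem}

\begin{proof}
Use induction on $|s|$, the case $s=\emptyset$ being trivial. Let $\xi=\max s$.

(1) If $\xi\notin s'$, apply the induction hypothesis to one of the $k$
constituent trees. If $\xi\in s'$, apply it with $s'\sm\{\xi\}$ to $k'$ of them
and take the union.

(2) Each of the $2k$ constituent trees contains an $(s\sm\{\xi\},k)$-tree lying
in one of the two sets. At least $k$ of these lie in the same set, and we take
the union of $k$ such trees.
\end{proof}

Fix a cofinal family $\{g_\xi:\xi<\dl\}$ in $({}^\lambda\lambda,\leq)$, and for
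each $\xi$ an interval partition $E_\xi$ bounding $g_\xi$.

\begin{lem}\label{tower}
There are interval partitions $F_\xi$, for $\xi<\dl$, such that
$\lambda\sm\beta$ contains an $(s,k)$-tree for all finite $s\sub\dl$, all
$k\geq1$ and all $\beta<\lambda$.
\end{lem}

\begin{proof}
Suppose that $F_\eta$ has been chosen for $\eta<\xi$, and that the conclusion
holds for all finite $s\sub\xi$. Trees are finite and $E_\xi$-classes are
bounded. So for each such $s$ and each $k$ there is a function
$v=v_{s,k}\in{}^\lambda\lambda$ such that every interval $[\beta,v(\beta))$
contains $k$ many $(s,k)$-trees, no two of which meet the same $E_\xi$-class.

There are at most $|\xi|+\aleph_0<\dl$ pairs $(s,k)$. Choose $w$ exceeding each
$v_{s,k}\circ v_{s,k}$ at unboundedly many points, and let $F_\xi$ bound $w$.

Fix $s$ and $k$, and consider any of the unboundedly many $\beta$ with
$v(v(\beta))<w(\beta)$. The adjacent intervals
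\[ [\beta,v(\beta))\quad\text{and}\quad[v(\beta),v(v(\beta))) \]
together meet at most two $F_\xi$-classes. As the classes are intervals, one of
the two lies inside a single class. It then contains an
$(s\cup\{\xi\},k)$-tree. This continues the recursion.
\end{proof}

Call $A\sub\lambda$ \emph{large} if $A\sm\beta$ contains an $(s,k)$-tree for all
$s$, $k$ and $\beta$. Suppose that $A$ fails this for $(s,k,\beta)$ and $A'$
fails it for $(s',k',\beta')$. By Lemma \ref{pigeon}, $A\cup A'$ fails it for
\[ (s\cup s',\ 2\max\{k,k'\},\ \max\{\beta,\beta'\}). \]
Thus the sets which are not large form an ideal. It contains the bounded sets,
and it is proper by Lemma \ref{tower}. Let $\CU$ be an ultrafilter disjoint from
this ideal; it is uniform.

\begin{lem}\label{star}
$\CU$ satisfies $(*)$.
\end{lem}

\begin{proof}
Given $g$, choose $\xi$ with $g\leq g_\xi$. Let $w(\alpha)$ be the least ordinal
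above the $F_\xi$-class of $\alpha$. Take $A\in\CU$ and $k<\omega$. Since $A$
contains a $(\{\xi\},2k+1)$-tree, there are $a_0<\dots<a_{2k}$ in $A$ which lie
in distinct $E_\xi$-classes and in a single $F_\xi$-class.

If $i<k$ and $\alpha\leq a_{2i}$, then $g(\alpha)<a_{2i+2}$, for otherwise
$[\alpha,g_\xi(\alpha)]$ would meet three $E_\xi$-classes. Hence
$h_A(g(\alpha))\leq a_{2i+2}$. By induction,
\[ (h_A\circ g)^k(a_0)\leq a_{2k}<w(a_0). \qedhere \]
\end{proof}

By Proposition \ref{chain}, the clone $C_\CU$ proves Theorem \ref{regular}.
\qed

\bigskip

\noindent{\bf Proof of Theorem \ref{singular}.} Let $\kappa=\cf\lambda$, and fix
an increasing sequence of cardinals $\la\lambda_i:i<\kappa\ra$ with supremum
$\lambda$ and $\lambda_0>\kappa$. We code each unary operation by the sequence
of its bounded pieces, a device familiar from proofs of Silver's theorem on
singular cardinals.

Since $\lambda$ is a strong limit, there are only $\lambda$ pairs $(i,p)$ where
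$i<\kappa$ and $p$ is a partial function from $\lambda_i$ to $\lambda_i$. Assign
them distinct codes $\code{i,p}\in\lambda$. For a unary operation $f$, define
$c_f:\kappa\to\lambda$ and $n_f:\lambda\to\kappa$ by
\[ c_f(i)=\code{i,\,f\cap(\lambda_i\times\lambda_i)},\qquad
n_f(x)=\min\{i:x,f(x)<\lambda_i\}. \]

Suppose towards a contradiction that $D$ is an exceptional clone on $\lambda$.
By Lemma \ref{absorb} we may assume that $D$ contains the following operations,
of which there are at most $\lambda$, again because $\lambda$ is a strong limit:
\begin{enumerate}
\item[(a)] an injective binary operation, and $n_{\mathrm{id}}$;
\item[(b)] for each $\tau:\kappa\to\kappa$, one unary operation extending
$\tau$;
\item[(c)] binary operations $\ev$ and $\res$ such that
\begin{align*}
\ev(\code{i,p},x)&=p(x)&&\text{for }x\in\dom p,\\
\res(\code{i,p},j)&=\code{j,\,p\cap(\lambda_j\times\lambda_j)}
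&&\text{for }j\leq i;
\end{align*}
\item[(d)] every binary $q$ for which there is a $\gamma<\lambda$ such that
$q(x,z)=x$ unless $x$, $z$ and $q(x,z)$ are all below $\gamma$.
\end{enumerate}
Put
\[ R=\{u\rest\kappa:u\in D\text{ is unary}\}. \]
Then $D\sub\Pol(R)$, and ${}^\kappa\kappa\sub R$ by (b). We shall see that
$\Pol(R)$ lies in a maximal clone.

\begin{lem}\label{missing}
There is a unary operation $f$ with $c_f\notin R$.
\end{lem}

\begin{proof}
Otherwise each $c_f$ extends to a member of $D$. For every unary $f$ we have
\[ f(x)=\ev(c_f(n_f(x)),x), \]
so $f\in D$ whenever $n_f\in D$. If $\ran f\sub\kappa$, then
$n_f=n_{\mathrm{id}}$ and hence $f\in D$. But every $n_f$ has its range in
$\kappa$. So $D$ contains all unary operations, and $D=\CO_\lambda$ by (a) and
Proposition \ref{folk}(2), a contradiction.
\end{proof}

Fix such an $f$ and write $c=c_f$.

\begin{lem}\label{bounded}
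For every $r\in R$, the set $\{i<\kappa:c(i)\in\ran r\}$ is bounded in $\kappa$.
\end{lem}

\begin{proof}
If not, choose $\tau:\kappa\to\kappa$ so that each $r(\tau(j))$ equals $c(i)$
for some $i\geq j$. Then $c(j)=\res(r(\tau(j)),j)$ for all $j<\kappa$. By (b)
and (c) this gives $c\in R$.
\end{proof}

For a unary operation $g$, define
\[ \pi_g(x,z)=\begin{cases} g(x)&\text{if }z=c(n_g(x)),\\
x&\text{otherwise.}\end{cases} \]

\begin{lem}\label{locked}
For every unary $g$, both $n_g$ and $\pi_g$ belong to $\Pol(R)$.
\end{lem}

\begin{proof}
For $n_g$ this holds because ${}^\kappa\kappa\sub R$. For $\pi_g$, let
$r,r'\in R$. By Lemma \ref{bounded} there is a $j<\kappa$ such that
$c(i)\notin\ran r'$ for all $i\geq j$. Let $q(x,z)$ be $\pi_g(x,z)$ if
$n_g(x)<j$, and $x$ otherwise. By the choice of $j$,
\[ \pi_g(r,r')=q(r,r'). \]
As $j<\cf\lambda$, some $\gamma<\lambda$ exceeds $\lambda_j$ and all $c(i)$ with
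$i<j$. This $\gamma$ shows that $q$ is one of the operations in (d). Therefore
$q(r,r')\in R$.
\end{proof}

Finally, let $\tilde c$ be a unary operation extending $c$. It sends
$\mathrm{id}\rest\kappa\in R$ to $c\notin R$, so $\Pol(R)$ is proper. On the
other hand, every unary $g$ satisfies
\[ g(x)=\pi_g(x,\tilde c(n_g(x))). \]
By Lemma \ref{locked}, (a) and Proposition \ref{folk}(2), we get
$\la\Pol(R)\cup\{\tilde c\}\ra=\CO_\lambda$. Proposition \ref{folk}(1) now puts
$\Pol(R)$, and with it $D$, inside a maximal clone. This contradiction proves
Theorem \ref{singular}. \qed

\bigskip

\noindent{\bf Proof of Theorem \ref{forcing}.} We lift the chain of Theorem
\ref{regular} from $\omega$ to $\lambda$. Force with the finite support
iteration of Hechler forcing of length $(\lambda^{\aleph_0})^+$ (see
\cite{Bla}), and work in the extension. Call the sets of the ground model
\emph{old}, and let $S$ be the set of old functions from $\omega$ to $\lambda$.
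We use two standard properties of the extension.
\begin{enumerate}
\item[(i)] $|S|<\mathfrak b$.
\item[(ii)] If $I$ is old and $f:I\to\lambda$, then there is an old
$d:I\times\omega\to\lambda$ with $f(x)\in\{d(x,j):j<\omega\}$ for all $x\in I$.
\end{enumerate}
The second holds in every ccc extension \cite[Chapter VII]{Kun}.

Let $\CU$ be a uniform ultrafilter on $\omega$ satisfying $(*)$, as given by
Lemma \ref{star}. By (i), some $e\in{}^\omega\omega$ eventually dominates all
old members of ${}^\omega\omega$. The clone
\[ K_0=\la C_\CU\cup\{e\}\ra \]
on $\omega$ is proper by Lemma \ref{notop}. It contains $\max$ and the
constants. So by Lemma \ref{compare}(1) it contains every unary operation which
is eventually bounded by an old one. It also contains every old operation $p$
on $\omega$, since $p(\bar x)\leq p^*(\max\bar x+1)$.

\begin{defn}
For a clone $K\supseteq K_0$ on $\omega$, let
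\[ R_K=\{\sigma\circ h:\sigma\in S\text{ and }h\in K\text{ is unary}\},
\qquad \widehat K=\Pol(R_K)\sub\CO_\lambda. \]
Let $\rho:\lambda\to\omega$ be the identity on $\omega$ and $0$ elsewhere. For
$p\in\CO_\omega$, define $p^\rho\in\CO_\lambda$ by
$p^\rho(x_1,\dots,x_n)=p(\rho(x_1),\dots,\rho(x_n))$.
\end{defn}

\noindent The members of $R_K$ with values in $\omega$ are exactly the unary
members of $K$. Indeed, such a sequence $\sigma\circ h$ equals
$(\rho\circ\sigma)\circ h$, and $\rho\circ\sigma$ is old.

\begin{lem}\label{lift}
Let $K\supseteq K_0$ be a clone on $\omega$.
\begin{enumerate}
\item An $n$-ary operation $f$ is in $\widehat K$ if and only if
$f(\bar\sigma)\in R_K$ for all $\bar\sigma\in S^n$.
\item For $p\in\CO_\omega$, we have $p^\rho\in\widehat K$ if and only if
$p\in K$.
\end{enumerate}
In particular, $\widehat K$ contains all old operations on $\lambda$, the map
$K\mapsto\widehat K$ is strictly increasing, and $\widehat K$ is proper when $K$
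is.
\end{lem}

\begin{proof}
Fix an old bijection $t:\omega^n\to\omega$, with inverse $(t_1,\dots,t_n)$.

(1) The condition is necessary because $S\sub R_K$. For sufficiency, take
$r_i=\sigma_i\circ h_i$ in $R_K$ and put $h=t(h_1,\dots,h_n)\in K$. Then
\[ f(r_1,\dots,r_n)=f(\sigma_1\circ t_1,\dots,\sigma_n\circ t_n)\circ h. \]
This is in $R_K$, since $r\in R_K$ implies $r\circ h\in R_K$.

(2) Let $p$ be $n$-ary. If $p\in K$, then
$p^\rho(\bar\sigma)=p(\rho\circ\sigma_1,\dots,\rho\circ\sigma_n)$ is in $K$ for
all $\bar\sigma\in S^n$, and (1) applies. If $p^\rho\in\widehat K$, then
$p(t_1,\dots,t_n)$ is in $R_K$ and so in $K$. Composing it with $t$ gives
$p\in K$.
\end{proof}

Now let $H$ be any clone on $\lambda$ containing $\widehat{K_0}$, and put
\[ K=\{p\in\CO_\omega:p^\rho\in H\}. \]
The map $p\mapsto p^\rho$ respects composition, and $K\supseteq K_0$ by Lemma
\ref{lift}(2). So $K$ is a clone.

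\begin{lem}\label{below}
$H\sub\widehat K$.
\end{lem}

\begin{proof}
Let $f\in H$ be $n$-ary, let $\bar\sigma\in S^n$, and put $r=f(\bar\sigma)$. By
(ii), $\ran r$ is contained in the range of an old injection
$\sigma':\omega\to\lambda$. Take an old left inverse $t:\lambda\to\omega$ of
$\sigma'$, and put $h=t\circ r$. Then
\[ h^\rho(x)=t\bigl(f(\sigma_1(\rho(x)),\dots,\sigma_n(\rho(x)))\bigr) \]
is a composition of $f$ with old operations. Hence $h\in K$ and
$r=\sigma'\circ h\in R_K$. Apply Lemma \ref{lift}(1).
\end{proof}

\begin{lem}\label{full}
If $K=\CO_\omega$, then $H=\CO_\lambda$.
\end{lem}

\begin{proof}
Let $f$ be an $n$-ary operation on $\lambda$. By (ii) there are an old operation
$d$ and a function $\varphi:\lambda^n\to\omega$ with
$f(\bar x)=d(\bar x,\varphi(\bar x))$. It suffices to show that $\varphi\in H$.

By (i), there is a strictly increasing $p\in{}^\omega\omega$ which eventually
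dominates $\varphi(\bar\sigma)$ for every $\bar\sigma\in S^n$. Define
\[ \nu(\bar x)=\min\{j<\omega:\varphi(\bar x)\leq p(j)\},\qquad
m(\bar x,z)=\min\{\varphi(\bar x),\rho(z)\}. \]
For $\bar\sigma\in S^n$ and $\sigma'\in S$, the sequence $\nu(\bar\sigma)$ is
eventually bounded by the identity, and $m(\bar\sigma,\sigma')$ is bounded by
the old function $\rho\circ\sigma'$. Both sequences therefore lie in $K_0$. By
Lemma \ref{lift}(1), $\nu$ and $m$ belong to $\widehat{K_0}\sub H$. Also
$p^\rho\in H$ by hypothesis, and
\[ \varphi(\bar x)=m(\bar x,p^\rho(\nu(\bar x))). \qedhere \]
\end{proof}

We can now see that $\widehat{K_0}$ is exceptional. It is proper by Lemma
\ref{lift}. If $H\supseteq\widehat{K_0}$ is proper, then so is the associated
clone $K$, by Lemma \ref{full}. Since $K\supseteq C_\CU$, Proposition
\ref{chain} gives a proper clone $L\supsetneq K$ on $\omega$. By Lemmas
\ref{lift} and \ref{below},
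\[ H\sub\widehat K\subsetneq\widehat L\subsetneq\CO_\lambda. \]
So $H$ is not maximal, and Theorem \ref{forcing} is proved. \qed

\section{Conclusion}

Theorems \ref{regular} and \ref{singular} decide the question in ZFC for every
infinite cardinal except the singular ones which are not strong limits. For
these we have shown only that a negative answer is consistent.

\medskip

\noindent{\bf Open Problem 1:} Is it consistent that $\Cl(\lambda)$ is dually
atomic for some singular $\lambda$ which is not a strong limit?

\medskip

There is a parallel question for permutation groups, where Baumgartner, Shelah
and Thomas \cite{BST} obtained a consistent counterexample.

\medskip

\noindent{\bf Open Problem 2:} Does ZFC prove that some proper subgroup of
$\mathrm{Sym}(\omega)$ lies in no maximal subgroup?

\medskip

\noindent Our argument does not carry over. Lemma \ref{compare} recovers $g$
from an upper bound for it by means of an operation with an extra variable, and
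no such operation is available in a group of permutations.

\end{document}
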